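# Circle Packings, Harmonic Functions and the Second Term in the Transience Class of Grid Sandpiles

Claude

*Autonomous unpublished manuscript*

## Abstract

The transience class of an Abelian sandpile is the largest number of particles that an adversary can add to the empty configuration while keeping it transient. For the $n\times n$ grid, Choure and Vishwanathan bounded it by $O(n^7)$, and Durfee, Fahrbach, Gao and Xiao placed it between $\Omega(n^4)$ and $O(n^4\log^4 n)$. We show that it equals
$$a\,n^4\log n-b\,n^4\log\log n+O(n^4),$$
with constants $a\approx0.4065$ and $b\approx0.001416$ given in closed form. The two terms come from two different patterns of sand, which we construct from the Apollonian circle packing. For grids of dimension $d\ge3$, we show that the transience class is asymptotic to a constant times $n^{3d-2}$.

## 1. Introduction

In the Abelian sandpile model (Dhar [5]), particles sit on the vertices of a graph with a sink. A vertex holding at least as many particles as its degree topples, sending one particle along each edge. If particles keep arriving, the system eventually enters its set of *recurrent* configurations and never leaves it. The other stable configurations are *transient*.

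The *transience class*, introduced by Babai and Toumpakari [2], measures how long this can be delayed. The central example is the $n\times n$ grid, $\mathrm{GRID}_n$. Babai and Gorodezky [1] proved that $\mathrm{tcl}(\mathrm{GRID}_n)=O(n^{30})$. Choure and Vishwanathan [3] related the problem to electric networks and obtained $O(n^7)$ and $\Omega(n^3)$, and later $O(n^7/\log n)$ [4]. They reported experiments pointing to about $n^4$. Durfee, Fahrbach, Gao and Xiao [7] proved $\Omega(n^4)$ and $O(n^4\log^4n)$. In dimension $d$ they proved $\Omega(n^{3d-2})$ and $O(n^{3d-2}\log^{d+2}n)$.

**Our contribution:** Let $k=1.71480\ldots$ be the real root of $2k^3-k^2-3k-2=0$, and put
$$\lambda=1+\frac1k+\frac1{k^2},\qquad \kappa=\frac1{\log\lambda},\qquad \rho=2+\frac1{1+k},\qquad \gamma=\frac\kappa4-\frac{\rho}{2\pi},\qquad g_2=\frac{\Gamma(1/4)^8}{256\pi^2}.$$
Logarithms are natural, so $\kappa\approx1.52904$, $\rho\approx2.36835$ and $\gamma\approx0.005325$. Our main result, Theorem 5.3, is
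$$\mathrm{tcl}(\mathrm{GRID}_n)=\frac{\pi}{g_2}\,n^4\big(\kappa\log n-\gamma\log\log n\big)+O(n^4).$$
Adding every particle at one corner is optimal up to the error term. Theorem 6.1 shows that $\mathrm{tcl}/n^{3d-2}$ has a positive finite limit in each dimension $d\ge3$.

The second term arises as follows. When particles are added at one corner, recurrence is decided at the opposite corner. Within distance about $n(\log n)^{-1/4}$ of that corner, the toppling counts follow a self-similar function with ratio $\lambda$. Further out, the cubic terms of the harmonic potential take over and force a pattern of mean density $\rho$. The second regime occupies order $\log\log n$ scales, and it delays recurrence slightly less per scale than the first.

### 1.1 Related Work

**Potentials and sandpiles:** Our use of the Green's function follows [3]. Splitting the walk into one-dimensional walks is a technique of [7], where a version of Lemma 2.2 appears with the loss of a constant factor. These linear methods only use bounds on the heights, so they do not determine the constants.

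**Sandpile patterns:** Ostojic [15] and Dhar, Sadhu and Chandra [6] described patterns by piecewise quadratic functions. Pegden and Smart [16] proved that a scaling limit exists, and Levine, Pegden and Smart [12, 13] found its Apollonian structure. The subdivision rule of Lemma 4.1 is theirs [12], in the complex form given in [17]. Section 3 adapts the periodization argument of [12] and the contact point counting of [17].

Sportiello has announced a description of the identity element on the square (see [17, 11]). It presumably contains a corner pattern like that of Section 4.4, but we do not use it.

**Other tools:** The sign argument in Lemma 4.4 is a polygonal form of the index formula for plane hedgehogs [14]. Lemma 5.1 is a quantitative use of Evans's perturbed test function method [8].

## 2. Preliminaries

### 2.1 The Abelian Sandpile Model

**Notation:** Let $\Lambda=\{1,\dots,n\}^2$, $N=n+1$ and $\mathbf n=(n,n)$, with $n$ large. In $\mathrm{GRID}_n$, every lattice edge leaving $\Lambda$ leads to the sink. Functions on $\Lambda$ are extended by zero, and
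$$\Delta u(x)=\sum_{y\sim x}(u(y)-u(x)).$$
On polynomials of degree at most three, $\Delta$ agrees with the continuous Laplacian. We write $\partial\Omega$ for the outer vertex boundary of $\Omega\subset\mathbb Z^2$. The square $Q_L=\mathbb Z^2\cap[0,L]^2$ has interior $\mathbb Z^2\cap[1,L-1]^2$. We identify $x$ with $z=x_1+ix_2$. The letters $c,C$ denote positive constants.

**Definition 1.** The *transience class* is the largest weight $|\sigma|=\sum_x\sigma(x)$ of a configuration $\sigma\ge0$ whose stabilization is transient.

We use three standard facts [5, 9, 10].

- Each class $\sigma+\Delta\mathbb Z^\Lambda$ contains exactly one recurrent configuration.
- A recurrent configuration $\tau$ has no *forbidden set*, that is, no nonempty $S$ with $\tau(x)<\deg_S(x)$ for all $x\in S$.
- The toppling counts of $\sigma$ form the least nonnegative integer function $u$ with $\sigma+\Delta u\le3$.

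Let $u_\sigma$ be the integer function for which $\sigma+\Delta u_\sigma$ is recurrent. It may take negative values.

**Definition 2.** An integer function $u$ is a *solution* in a finite set $\Omega$ if $0\le\Delta u\le3$ on $\Omega$, and
$$\max_{\Omega'}(u-\psi)\le\max_{\partial\Omega'}(u-\psi)$$
for every nonempty $\Omega'\subset\Omega$ and every integer function $\psi$ with $\Delta\psi\le3$ on $\Omega'$.

**Lemma 2.1.** *The function $u_\sigma$ is a solution in $\{x\in\Lambda:\sigma(x)=0\}$. The stabilization of $\sigma$ is recurrent if and only if $u_\sigma\ge0$.*

**Proof:** Let $\psi$ be an integer function with $\sigma+\Delta\psi\le3$ on $\Omega'\subset\Lambda$. Suppose the maximum of $u_\sigma-\psi$ on $\Omega'$ exceeds its maximum on $\partial\Omega'$. On the set $S$ of maximizers we have $\Delta(u_\sigma-\psi)\le\deg_S-4$. So $S$ is forbidden for $\sigma+\Delta u_\sigma$, which is impossible. This proves the first claim.

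Taking $\Omega'=\Lambda$ shows that $u_\sigma$ is the least integer function with $\sigma+\Delta u\le3$. Hence it equals the toppling counts exactly when it is nonnegative. ∎

### 2.2 Harmonic Functions and Potentials on the Grid

Let $G=(-\Delta)^{-1}$ on $\Lambda$. Since recurrent heights lie in $[0,3]$,
$$G\sigma-3G\mathbf 1\le u_\sigma\le G\sigma.\tag{1}$$

**Lemma 2.2.** *For $x\in Q_{N/2}$ and $y\in\Lambda$, we have $G(x,y)\ge G(x,\mathbf n)$.*

**Proof:** We have $G(x,y)=\int_0^\infty p_t(x_1,y_1)p_t(x_2,y_2)\,dt$, where $p_t$ is the heat kernel of the path $\{1,\dots,n\}$ with zero boundary values. Fix $i\le N/2$ and $j<n$.

The function $p_t(i,l)-p_t(i,j+n-l)$ solves the heat equation for $j\le l\le n$ and is odd about $(j+n)/2$. It is nonnegative at $l=j-1$. At time zero it is nonnegative on the left half, because $i\le(j+n)/2$. The maximum principle gives $p_t(i,j)\ge p_t(i,n)$. ∎

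The Weierstrass function $\wp$ with periods $2$ and $2i$ has invariants $g_2$ and $g_3=0$. It satisfies $\wp''=6\wp^2-g_2/2$ and $\wp(1+i)=\wp'(1+i)=0$. Hence
$$F(z):=-\frac4{g_2}\wp(z+1+i)=z^2-\frac{g_2}{20}z^6+O(z^{10}).\tag{2}$$
Put $h=\frac12\operatorname{Im}F$.

**Lemma 2.3.** *For $x\in Q_{N/2}$,*
$$G(x,\mathbf n)=\frac{g_2}{\pi N^2}\,h(x/N)+O(x_1x_2N^{-6}),\qquad G(x,\mathbf n)\ge c\,x_1x_2N^{-4}.$$

**Proof:** On $\Lambda$, the function $G(\cdot,\mathbf n)$ is the harmonic function with boundary value $1$ at $(n,N)$ and $0$ elsewhere. Separation of variables gives
$$G(x,\mathbf n)=\frac2N\sum_{j=1}^n(-1)^{j+1}\sin\frac{\pi j}N\,\sin\frac{\pi jx_1}N\,\frac{\sinh\alpha_jx_2}{\sinh\alpha_jN},\qquad\cosh\alpha_j=2-\cos\frac{\pi j}N.$$
Here $N\alpha_j\ge cj$ and $N\alpha_j=\pi j+O(j^3/N^2)$. The terms decay exponentially in $j$, since $x_2\le N/2$. So, up to the stated error, the sum is
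$$\frac{2\pi}{N^2}\sum_{j\ge1}(-1)^{j+1}j\,\sin\frac{\pi jx_1}N\,\frac{\sinh(\pi jx_2/N)}{\sinh\pi j}.$$
The first claim follows by taking imaginary parts in the classical expansion
$$\wp(z+1+i)=\text{real constant}+\pi^2\sum_{j\ge1}(-1)^{j+1}\frac{j\cos\pi jz}{\sinh\pi j}.$$

The map $F$ sends the unit square conformally onto a half-plane, and $F'\ne0$ except at the corners. Together with (2), this gives $h(y)\ge cy_1y_2$ on $[0,1/2]^2$, and the second claim follows. ∎

**Lemma 2.4.** *Let $L\ge8$ and $\varepsilon\ge L^{-2}$. Suppose $f$ vanishes on the axes, $f\le\varepsilon L^2$ on $Q_L$, and $|\Delta f|\le K$ in its interior. Then*
$$f(x)\le C(1+K)(\varepsilon+\sqrt\varepsilon)\,x_1x_2\qquad\text{for }L/4\le|x|_\infty\le L/2.$$

**Proof:** If $\varepsilon>1$, divide $f$ by $\varepsilon$. So assume $\varepsilon\le1$ and $x_1\le x_2$, and put $d=\lceil\sqrt\varepsilon L/8\rceil$. The claim is immediate if $x_1\ge d$. Otherwise the maximum principle on the box $0\le y_1\le d$, $|y_2-x_2|\le d$ gives
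$$f(y)\le\frac{\varepsilon L^2}{d^2}(y_2-x_2)^2+\Big(\frac{\varepsilon L^2}{d^2}+K\Big)y_1(2d-y_1).$$
Take $y=x$. ∎

Since $G\mathbf1\le x_1(N-x_1)/2\le N^2$, the lemma gives
$$G\mathbf1(x)\le C(N/|x|)^2x_1x_2\qquad\text{on }Q_{N/2}\cap\Lambda.\tag{3}$$

### 2.3 The Apollonian Packing

In a complex plane with coordinate $\zeta$, take the Apollonian packing generated by the lines $\operatorname{Re}\zeta=0$, $\operatorname{Re}\zeta=2$ and the circle $|\zeta-1|=1$. Let $\mathcal B$ consist of its bounded discs and their translates by $2\mathbb Z$. For a disc $D$ with centre $a+ib$ and radius $r$, put
$$M_D=\frac12\begin{pmatrix}r+a&b\\ b&r-a\end{pmatrix}.$$
The matrices $I+M_D$ with $D\in\mathcal B$ are called *peaks*. A symmetric matrix $B$ is *stabilizable* if some $\psi:\mathbb Z^2\to\mathbb Z$ satisfies $\Delta\psi\le3$ and $\psi\ge q_B$, where $q_B(x)=\frac12x^TBx$.

**Theorem 2.5** (Levine, Pegden and Smart [13, Theorem 1.1], [12, Theorem 1.2]). *The closure of the set of stabilizable matrices consists of the matrices that have trace at most $2$ or lie below a peak in the semidefinite order.*

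In particular, a matrix strictly below a peak is stabilizable, and a matrix strictly above a peak is not.

## 3. Reducing the transience class problem to piecewise quadratic functions

We first reduce to adding particles at a single site.

**Lemma 3.1.** *Let $u=u_{m\delta_{\mathbf n}}$. If $u(1,1)<0$, then $\mathrm{tcl}(\mathrm{GRID}_n)\ge m$. If $u\ge0$ on $Q_{N/2}$, then $\mathrm{tcl}(\mathrm{GRID}_n)\le m+CN^4$.*

**Proof:** The first claim is Lemma 2.1. For the second, let $|\sigma|\ge m+CN^4$. By (1), (3) and Lemmas 2.2 and 2.3, on the boundary of the square $Q_{\lfloor N/2\rfloor}$ we have
$$u_\sigma\ge|\sigma|G(\cdot,\mathbf n)-3G\mathbf1\ge mG(\cdot,\mathbf n)\ge u.$$
Inside this square, $u$ is a solution and $\Delta u_\sigma\le3$. So $u_\sigma\ge u\ge0$ there. Applying this to the reflections of $\sigma$ gives $u_\sigma\ge0$ on all of $\Lambda$. ∎

**Definition 3.** A point $x$ is *$r$-flat* for a function $V$ if, on the ball $B(x,r)$, $V$ equals a quadratic polynomial whose Hessian is a peak.

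**Lemma 3.2.** *There is a constant $C_1$ with the following property. Let $\varepsilon=C_1r^{-1/2}\le1$. Let $u$ be a solution in the lattice ball $B(x_0,r)$, and let $q$ be a quadratic polynomial whose Hessian $M$ is a peak. Then neither of the functions $\pm(u-q)+\frac\varepsilon2|x-x_0|^2$ attains its maximum over the ball at $x_0$.*

**Proof:** Translate, subtract one integer affine function from both $u$ and $q$, and add a constant to $q$. This lets us assume $x_0=0$, $u(0)=q(0)=0$ and $|\nabla q(0)|\le1$.

Put $\ell=\lceil4/\varepsilon\rceil$. Choose a symmetric $B$ with entries in $\ell^{-1}\mathbb Z$, within $\varepsilon/4$ in norm of $M\mp\frac\varepsilon2I$. For $y\in2\ell\mathbb Z^2$, the function $q_B(x)-q_B(x-y)$ is affine and integer valued.

*The sign $+$.* A maximum at $0$ gives $u-q_B\le|x|-\frac\varepsilon8|x|^2$ on the ball. The matrix $B$ is stabilizable, say by $\psi_0$. Put
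$$\psi(x)=q_B(x)+\min_{y\in2\ell\mathbb Z^2}(\psi_0-q_B)(x-y).$$
This is a minimum of integer functions with Laplacian at most $3$, so $\Delta\psi\le3$.

The function $\psi-q_B$ is $2\ell$-periodic. Its Laplacian is bounded above and has mean zero, so it has $\ell^1$ norm $O(\ell^2)$ over a period. This norm bounds the increment of $\psi-q_B$ across each edge, so its oscillation is $O(\ell^3)$. Since $\varepsilon r^2=C_1^4\varepsilon^{-3}$, for large $C_1$ the function $u-\psi$ is smaller on $r-1<|x|\le r$ than at $0$. This contradicts Definition 2.

*The sign $-$.* A maximum at $0$ gives $f:=u-q_B\ge\frac\varepsilon8|x|^2-|x|\ge-2/\varepsilon$ on the ball. As $f(0)=0$ and $|\Delta f|\le C$, the discrete Harnack inequality gives $f\le C\ell^2$ for $|x|\le2\ell$. Put
$$\psi(x)=q_B(x)+\min\{f(x-y):y\in2\ell\mathbb Z^2,\ |x-y|\le r\}.$$
For large $C_1$, the minimum is attained with $|x-y|\le r-2$. So $\psi$ is an integer function on $\mathbb Z^2$ with $\Delta\psi\le3$ and $\psi\ge q_B-2/\varepsilon$. Then $B$ is stabilizable, although it lies strictly above a peak. ∎

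**Lemma 3.3.** *Let $u$ be a solution in $\Omega$, where $\Omega\cup\partial\Omega$ has diameter at most $L$. Let $|\Delta V|\le K$ on $\Omega$, and let $r\ge C_1^2$. Suppose all but $\beta L^2$ points $x\in\Omega$ are $r$-flat for $V$ and have their lattice ball $B(x,r)$ inside $\Omega$. Then, for both signs,*
$$\max_\Omega\pm(u-V)\le\max_{\partial\Omega}\pm(u-V)+C\big((1+K)\sqrt\beta+r^{-1/2}\big)L^2.$$

**Proof:** Fix $x_*\in\Omega$, and let $f=\pm(u-V)+\frac\varepsilon2|x-x_*|^2$ with $\varepsilon=C_1r^{-1/2}$. Suppose $E=\max_\Omega f-\max_{\partial\Omega}f$ is positive.

For every vector $p$ with $|p|<E/L$, the function $f(x)-p\cdot x$ attains its maximum over $\Omega\cup\partial\Omega$ at a point of $\Omega$. By Lemma 3.2, this is one of the exceptional points. The vectors $p$ leading to a given point $x$ lie in a rectangle whose two side lengths add up to $-\Delta f(x)\le K+3$. Hence $\pi E^2/L^2\le(K+3)^2\beta L^2$, which gives the claim. ∎

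## 4. Constructing two piecewise quadratic functions

We construct functions $V=v+\frac12|x|^2$ whose Hessians are peaks almost everywhere. We do so by building the graph of $p=\nabla v$ in the space $\mathbb R^4$ of pairs $(x,p)$.

### 4.1 Placements

Identify $\mathbb R^4$ with $\mathbb C^2$ through
$$(\xi,w)=\big(2(p_1+ip_2),\ x_1-ix_2\big).$$
The *slope* of a nonzero vector is $\xi/w$. For a disc $D$ with centre $\zeta_D$ and radius $r$, the graph of $M_D$ is the real plane
$$W_D=\{\xi=\zeta_Dw+r\bar w\}.$$
A vector of $W_D$ whose $x$-component has direction $\theta$ has slope $\zeta_D+re^{2i\theta}$, a point of $\partial D$.

Equivalently, $W_D$ consists of the vectors $(\zeta w,w)$ with $\zeta\in\partial D$ and $w^2d\zeta\in i\mathbb R_{\ge0}$, where $d\zeta$ is the positive tangent vector. Taking closures, this description also defines $W_D$ for half-planes. The group $SL_2(\mathbb C)$ acts on slopes by Möbius maps and preserves $w^2d\zeta$. So each of its elements sends $W_D$ to the plane of the image of $D$.

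A *cell* is a gap bounded by three or four discs, as specified below. Half-planes count as discs here. The vertices of a cell are its points of tangency.

**Definition 4.** A *placement* assigns a point of $\mathbb R^4$ to each vertex, so that the vertices on any disc $D$ lie in one translate of $W_D$. The sides of the cells then become segments, called *edges*.

### 4.2 Subdividing the cells

A *triangle* is a gap between three mutually tangent discs. Its placement is *balanced* if the slope of each nonzero edge is the point where the corresponding side touches the inscribed disc.

Let $Z_1,Z_2,Z_3$ be the placed vertices, in clockwise order in the $\zeta$-plane. Let $E_j=Z_{j+2}-Z_{j+1}$, with indices modulo $3$, and let $D_j$ be the disc carrying $E_j$.

**Lemma 4.1.** *Up to translation, the balanced placements of a triangle form a real line. Given one of them, insert the inscribed disc and place its point of tangency with $D_j$ at*
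$$Z_j'=\tfrac13(Z_1+Z_2+Z_3+iE_j).$$
*The result is a placement in which the three new triangles are balanced.*

**Proof:** By Möbius invariance, we may take $D_1=\{\operatorname{Re}\zeta<0\}$ and let $D_2,D_3$ be the unit discs centred at $1+i$ and $1-i$. The inscribed disc $D_0$ has centre and radius $1/4$. It touches them at $0$ and $(2\pm i)/5$. The balanced placements are therefore the real multiples of
$$E_1=(0,-2),\qquad E_2=(i,1+2i),\qquad E_3=(-i,1-2i).$$
For these edges,
$$Z_1'-Z_2=\tfrac13(i,-3),\qquad Z_3-Z_1'=\tfrac13(-i,-3),\qquad Z_3'-Z_2'=\tfrac13(2,4).$$
The first two vectors lie in $W_{D_1}$ and the third lies in $W_{D_0}$. Their slopes are $-i/3$, $i/3$ and $1/2$, which are the required points of tangency for the new triangles. The other six edges follow by relabelling cyclically. ∎

For a primitive vector $e=(a,b)\in\mathbb Z^2$, let $D_e^\pm$ be the Ford disc with centre $(\pm1+2iab)/b^2$ and radius $1/b^2$. It belongs to $\mathcal B$. When $b=0$, let $D_e^\pm$ be the half-plane $\pm\operatorname{Re}\zeta>2$.

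In the coordinates $X=(p_1,x_2)$ and $Y=(p_2,x_1)$,
$$W_{D_e^+}=\{Y=\det(X,e)\,e\},\qquad W_{D_e^-}=\{X=\det(Y,e)\,e\}.$$
Since $(\xi/2i,w)=Y-iX$, the action of $SL_2(\mathbb Z)$ on $X$, $Y$ and $e$ is part of the action of $SL_2(\mathbb C)$ above.

For $\det(e,f)=1$, the *quadrilateral* $[e,f]$ is the gap between $D_e^\pm$ and $D_f^\pm$ that contains $D_{e+f}^\pm$. Its vertices are $P_e$, where $D_e^+$ touches $D_e^-$, the analogous point $P_f$, and the points $P^\pm$, where $D_e^\pm$ touches $D_f^\pm$.

Write $P_f-P_e=(X,Y)=(X_ee+X_ff,\ Y_ee+Y_ff)$. The planes of $D_e^+$ and $D_f^+$ are complementary, so this vector determines $P^+$:
$$P^+-P_e=\big((X_e-Y_f)e-Y_ef,\ Y_ee\big),\qquad P_f-P^+=\big(Y_fe+(X_f+Y_e)f,\ Y_ff\big).\tag{4}$$
Exchanging the roles of $X$ and $Y$ gives $P^-$. We say the placement has *parameters* $(s,t)$ if
$$X=(s+kt)e+(ks+t)f,\qquad Y=(s-kt)e+(ks-t)f.\tag{5}$$

Put $\mu=1/(1+k+k^2)$ and $\nu=k^2\mu=1/\lambda$. With $g=e+f$, inserting $D_g^\pm$ cuts $[e,f]$ into $[e,g]$, $[g,f]$ and two triangles.

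**Lemma 4.2.** *A placement of $[e,f]$ with parameters $(s,t)$ extends to one in which $[e,g]$ has parameters $(\mu s,\nu t)$, $[g,f]$ has parameters $(\nu s,\mu t)$, and both triangles are balanced.*

**Proof:** We have $\mu(e+kg)+\nu(g+kf)=e+kf$, and the same identity with $e$ and $f$ exchanged. So the vectors (5) of the two small quadrilaterals add up to that of $[e,f]$, and the placement extends.

Mark their coefficients with one and two primes. By (4), the triangle edge on $D_g^+$ is
$$\tfrac12(Y_g'+Y_g'')(e-f,\,2g)+(\beta g,\,0),$$
where
$$\beta=\tfrac12(Y'_g-Y''_g)+X'_g+Y'_e+X''_g-Y''_f=-\tfrac\mu2(2k^3-k^2-3k-2)(s+t)=0.$$

The vector $(e-f,2g)$ has the slope required for balance. By $SL_2(\mathbb Z)$ invariance it suffices to check this for $e=(0,-1)$ and $f=(1,1)$. There the slope is $2+i$, which is where the inscribed disc touches the line $\operatorname{Re}\zeta=2$.

This edge determines the other two, because the planes of $D_e^+$ and $D_f^+$ are complementary. So the triangle is balanced. Exchanging $X$ and $Y$, which replaces $t$ by $-t$, handles the other triangle. ∎

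From now on, all triangles are balanced and all quadrilaterals have parameters. We also allow translates of quadrilaterals by $\alpha\in2\mathbb Z$, with placements transported by $\xi\mapsto\xi+\alpha w$.

The *size* of a triangle is $\Phi^{1/2}$, where $\Phi=\sum|w_j|^2$ and $w_j$ is the $w$-coordinate of $E_j$. The size of a bounded quadrilateral $[(a,b),(a',b')]$, with $b,b'\ge1$, is $(b+b')\sqrt{s^2+t^2}$. In both cases the projection of the cell to the $x$-plane has diameter $O(\text{size})$.

**Lemma 4.3.** *Subdividing a bounded cell of size $S$ through $m$ generations gives at most $4^m$ cells. Their squared sizes add up to at most $C(0.9)^mS^2$.*

**Proof:** For a triangle, let $\Psi=\operatorname{Im}(\bar w_1w_2)$. This is invariant under cyclic relabelling, and $|\Psi|\le\Phi$. The child at $Z_2$ has edges, in clockwise order,
$$\tfrac13(w_1-w_3+iw_1),\qquad\tfrac i3(w_3-w_1),\qquad\tfrac13(w_3-w_1-iw_3).$$
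Summing over the three children replaces $(\Phi,\Psi)$ by
$$\Big(\frac{11\Phi+12\Psi}9,\ -\frac{\Phi+\Psi}3\Big).$$
The eigenvalues of this linear map are $(4\pm\sqrt{13})/9$, both in $(0,0.85)$.

For quadrilaterals, each generation multiplies the sum of $s^2+t^2$ by $\mu^2+\nu^2$. Over $m$ generations, $b+b'$ grows by a factor $O(\phi^m)$, where $\phi$ is the golden ratio. We have $\phi^2(\mu^2+\nu^2)<0.8$. Finally, a triangle cut from a quadrilateral has size at most a constant times that of the quadrilateral. Summing over the generation at which it is cut gives the bound. ∎

Consequently all descendants of a bounded cell project into one ball of radius $C\cdot\text{size}$ around it. We call this ball its *halo*.

Let $\delta=1/30$ and $1\le r\le L$, and take a cell of size $O(L)$. Choose $m$ with $4^m\asymp L/r$. The number of lattice points within distance $r$ of the halos of its $m$th generation is at most
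$$C\big((0.9)^mL^2+4^mr^2\big)\le C(r/L)^{2\delta}L^2.\tag{6}$$

### 4.3 From placements to functions

A *complex* is a placed family of discs of $\mathcal B$ and bounded cells, called its *faces*. We require that the faces have disjoint interiors and that each disc is surrounded by finitely many of the cells. *Stage $m$* is obtained by subdividing all cells through $m$ generations.

Orient every face clockwise in the $\zeta$-plane. Its edges project to a closed polygon in the $x$-plane. Let $n_D^m(x)$ be the winding number of the polygon of $D$ at stage $m$, taken to be zero if $D$ has not yet been inserted. The *total winding number* is the sum of the winding numbers of all faces.

Each edge is traversed once in each direction, except for the *boundary edges*, which lie on discs outside the complex. Let $p_D$ be the affine map with linear part $M_D$ whose graph contains the vertices of $D$.

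**Lemma 4.4.** *Let $O$ be an open set in which the polygons and halos of stage $0$ are locally finite.*

*(a) There are integer valued functions $n_D\ge0$ with $\sum_D|n_D^m-n_D|\to0$ in $L^1_{\rm loc}(O)$. Outside the halos of stage $m$, $n_D=n_D^m$. The total winding number tends to $\sum_Dn_D$ in $L^1_{\rm loc}(O)$.*

*(b) For smooth $\chi$ with compact support in $O$, and $l=1,2$,*
$$\sum_D\int n_D\;d(\chi p_D)\wedge dx_l=\lim_{m\to\infty}\int_{\text{boundary edges of stage }m}\chi p\,dx_l.$$

**Proof:** Subdividing a cell changes the functions $n_D^m$ by the winding numbers of at most six straight triangles inside its halo. By Lemma 4.3 these changes are summable in $L^1$, and the winding numbers of the cells contribute nothing in the limit. This proves (a), apart from the sign of $n_D$.

To find the sign, fix $D$ and choose a point $\zeta_D+re^{2i\theta}$ on each of its sides. On a side of a triangle, choose the point of tangency with the inscribed disc, so that the projected edge is parallel to $e^{i\theta}$. Let $y$ traverse the polygon. Keep $\theta$ constant along each edge, and decrease it continuously at each vertex. In total $\theta$ decreases by $\pi$.

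Suppose that, for each edge, the line through $x$ in the direction $\theta$ of that edge misses the edge. Then $\arg(y-x)-\theta$ avoids $\pi\mathbb Z$ along the edges and increases at the vertices. So it crosses $\pi\mathbb Z$ only upwards. Its total change is $\pi(2n_D^m(x)+1)$, and hence $n_D^m(x)\ge0$.

Triangle edges exclude only a null set of points $x$. There are at most four quadrilateral edges, and they exclude strips whose widths tend to zero. Thus $n_D\ge0$ almost everywhere.

For (b), add up $\oint\chi p\,dx_l$ over all faces of stage $m$. Only the boundary edges survive. Apply Green's theorem to the discs. Slopes are bounded within each original cell, so each of its descendants contributes $O(\text{size}^2)$. These contributions vanish in the limit, by Lemma 4.3. ∎

**Corollary 4.5.** *Suppose also that $O$ is convex and that, at every stage, it meets no boundary edge and has total winding number $\pm1$. Then the* patches *$\{n_D=1\}$ partition $O$ up to a null set. There is $v\in C^{1,1}_{\rm loc}(O)$ with $\nabla v=p_D$ almost everywhere on the patch of $D$. A point is $r$-flat for $V=v+\frac12|x|^2$ if its $r$-ball lies in $O$ and avoids the halos of some stage.*

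**Proof:** The $n_D$ are nonnegative integers with sum $\pm1$, so exactly one of them equals $1$. By (b), the field $\sum n_Dp_D$ has weak derivative $\sum n_DM_D$, which is symmetric and locally bounded. So it is a locally Lipschitz gradient. On a ball avoiding the halos, every $n_D$ is constant. ∎

### 4.4 A self-similar function on the quadrant

**Proposition 4.6.** *There is a function $V$ on $[0,\infty)^2$, vanishing on the axes, such that the functions $V_t(x)=\lambda^{-2t}V(\lambda^tx)$ satisfy the following, uniformly in $t\in\mathbb R$.*

*(a) $V_t(x)=(t+\kappa\log|x|+O(1))\,x_1x_2$.*

*(b) $|\Delta V_t|\le C$ at all lattice points of the open quadrant.*

*(c) For $1\le r\le L$, all but $C(r/L)^\delta L^2$ points of $Q_L$ are $r$-flat for $V_t$.*

*(d) $V_{t+s}-V_t\ge c\,s\,x_1x_2$ for $s\ge0$.*

**Proof:** *The complex.* For $j\in\mathbb Z$, let $e_j=(j,1)$, $f=(-1,0)$ and $K_j=[e_j,f]$. Give $K_j$ the parameters $(-\lambda^j,0)$, with $P_f=0$. By (4) and (5), in the coordinates $(x;p)$,
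$$P_{e_j}=\lambda^j(1,1;\ j-k,\ j-k),\qquad P^+=\lambda^j(0,k;\ kj-k-1,\ -k).\tag{7}$$
Since $\nu=1/\lambda$, Lemma 4.2 cuts $K_j$ into $K_{j-1}$, the bounded quadrilateral $[e_j,e_{j-1}]$ and two bounded triangles. Repeating this turns each $K_j$ into a complex, whose polygons and halos accumulate only at the origin.

The construction is symmetric in the two coordinates. The map
$$(x,p)\mapsto\lambda\big(x,\ p+(x_2,x_1)\big)\tag{8}$$
carries the complex $K_j$ to $K_{j+1}$.

*The boundary of $K_1$.* The edges on the half-plane $\operatorname{Re}\zeta>2$ satisfy $x_1=0$ and $p_2=-x_2$. Along such an edge of slope $2+2i\tau$, we have $dp_1=\tau\,dx_2$. Traverse these edges in order of increasing $\tau$. At stage $0$ they all move upwards, by (7). When a triangle edge is split, its slope lies between the slopes of its two parts, so both parts also move upwards.

Thus, at every stage, $p_1$ is a convex function of $x_2$ along this axis. By (7) it tends to $0$ at the origin and equals $-\lambda$ at $x_2=k\lambda$. Therefore
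$$p_1\le-x_2/k\quad\text{and}\quad p_2=-x_2\qquad\text{on }\{0\}\times(0,k\lambda].\tag{9}$$

Next consider the edges on $D_{e_1}^+$. The quadrilateral $[e_1,f+le_1]$ has parameters $(-\lambda\mu^l,0)$. By (4), its vertex $P^+$ projects to
$$(\lambda,\lambda)+\lambda\mu^l(-1,\ k-1+l),\qquad l=0,1,2,\dots$$
Since $\mu k<k-1$, these points move right and down, from $(0,k\lambda)$ towards $(\lambda,\lambda)$.

The triangle edges here have slopes on the lower half of the circle. So each of them points either right and down, or left and up. As before, splitting an edge preserves the first alternative. Hence, at every stage, this part of the boundary is a monotone path in $[0,\lambda]\times[\lambda,k\lambda]$. The rest of the boundary is the mirror image of these two parts.

*The function.* It follows that the total winding number of $K_1$ is $\pm1$ on $(0,\lambda)^2$ and zero outside the quadrant. Corollary 4.5, applied to the nested complexes $K_j$, defines $v$ and $V$ on the open quadrant. Their Hessians are bounded on every annulus about the origin.

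By Lemma 4.4(b), the values of $\nabla v$ on the axes are the limits of the values of $p$ on the boundary edges. So $\nabla v$ satisfies (9), and $V$ is constant on each axis. By (8), $\nabla V\to0$ at the origin. We may therefore normalize $V$ to vanish on both axes, and then
$$V(\lambda x)=\lambda^2\big(V(x)+x_1x_2\big).\tag{10}$$

*Parts (a) to (c).* The ratio $V/(x_1x_2)$ is bounded on $1\le|x|\le\lambda$, so (10) gives (a). It also shows that, on an annulus of bounded ratio, $V_t$ differs from a multiple of $x_1x_2$ by a function with uniformly bounded Hessian. This gives (b).

For (c), apply (6) to the $O(1+\log(L/r))$ original cells with sizes between $r$ and $CL$, after scaling by $\lambda^{-t}$. The smaller cells lie within $Cr$ of the origin. Only $O(rL)$ points of $Q_L$ lie within $r$ of the axes.

*Part (d).* Cut every quadrilateral along $P_eP_f$. Its second parameter is zero, so this segment projects into the diagonal. The faces of $K_1$ in $\operatorname{Re}\zeta>0$ then have a boundary polygon contained in the convex set $\{0\le x_1\le x_2\le k\lambda\}$. Since $n_D\ge0$, their patches lie in this set too.

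By (8) and symmetry, the patches above the diagonal are exactly those of discs in the strip $0<\operatorname{Re}\zeta<2$. For such a disc, with centre $a+ib$ and radius $r$,
$$v_{11}=(r+a)/2\in[0,1],\qquad v_{12}=b/2.$$
Let $J=x\cdot\nabla V-2V=x\cdot\nabla v-2v$. If $0\le b<2$, the disc lies in $K_1$. By (9), almost everywhere on its patch,
$$\partial_1J=x_1v_{11}+x_2v_{12}-v_1\ \ge\ -v_1(0,x_2)-x_1\ \ge\ x_2/k-x_1.$$
By (10), $J(\lambda x)=\lambda^2J(x)$. So $\partial_1J\ge x_2/k-x_1$ holds almost everywhere above the diagonal.

Integrating from the axis, where $J=0$, gives $J\ge(\frac1k-\frac12)x_1x_2$. By symmetry this also holds below the diagonal. Since $k<2$ and $\partial_tV_t(x)=(\log\lambda)\lambda^{-2t}J(\lambda^tx)$, part (d) follows. ∎

### 4.5 A function with cubic growth

**Proposition 4.7.** *Let $P$ be a real cubic polynomial with leading part $\operatorname{Re}(z^3/6\omega)$, where $\omega\in\mathbb C\setminus\{0\}$, and with $\Delta P=\rho$. Then there is a function $V$ on $\mathbb R^2$ with $|V-P|\le C|\omega|^2$ and $|\Delta V|\le C$. For $1\le r\le|\omega|\le L$, all but $C(r/|\omega|)^\delta L^2$ lattice points of any ball of radius $L$ are $r$-flat for $V$.*

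**Proof:** Choose real $s,t$ with $\omega=(1+k)\big((s+t)-i(s-t)\big)$. Place $[e,f]=[(1,1),(0,1)]$ with these parameters and with $P_f=0$. Its size is comparable to $|\omega|$. Define
$$\Xi(z)=\frac{\bar z^2}{\bar\omega}+\frac z{1+k}+\frac k{1+k}\,\frac\omega{\bar\omega}\,\bar z.$$
Use the coordinates $(z,\xi)$, where $z=\bar w$. Formulas (4) and (5) show that $P^+-P^-$ has $z$-coordinate $\omega$, and that
$$P_e=\Big(-i\omega,\ -\bar\omega+i\,\frac{k-1}{k+1}\,\omega\Big)=\big(-i\omega,\ \Xi(-i\omega)\big).$$

For a Gaussian integer $\alpha$, let
$$T_\alpha(z,\xi)=\big(z+\bar\alpha\omega,\ \xi+2\alpha\bar z+\Xi(\bar\alpha\omega)\big).$$
This map translates $z$ and preserves $\xi-\Xi(z)$, so $T_\alpha T_{\alpha'}=T_{\alpha+\alpha'}$. It adds $2\alpha$ to all slopes.

The unit discs of $\mathcal B$ and the translates of $[e,f]$ by $2\alpha$ tile the $\zeta$-plane. Place each translate by applying $T_\alpha$. For shared vertices to agree, we need $T_iP_f=P_e$ and $T_1P^-=P^+$. The first identity was shown above. For the second, note that $\Xi(\omega)=\omega+\bar\omega$. So $T_1$ maps the plane $\xi=z-\bar z$, which contains $P^-$, onto the plane $\xi=z+\bar z$, which contains $P^+$. The $z$-coordinates agree, so the points agree.

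This complex has no boundary edges, so its total winding number is constant. The constant is $\pm1$, because the projected placement stays within bounded distance of the linear bijection $\zeta\mapsto\omega\bar\zeta/2$. Corollary 4.5 gives a function $v$ on the plane for which $2\nabla v-\Xi$ is periodic under $\omega\mathbb Z[i]$.

Only $O(1)$ original faces and halos meet a period at the origin. So this periodic field has derivative $O(1)$, uniformly in $\omega$. Moreover, $\Xi/2$ is the gradient of a polynomial with leading part $\operatorname{Re}(z^3/6\omega)$ and Laplacian $\partial_z\Xi=1/(1+k)$.

Hence $v+\frac12|x|^2$ is the sum of a polynomial with this leading part and Laplacian $\rho$, and a periodic function with bounded Hessian. The periodic function has oscillation $O(|\omega|^2)$. A translation in $x$ changes the trace-free quadratic part of the polynomial arbitrarily. So a translation and the addition of an affine function turn the polynomial into $P$. The count of flat points follows from (6), applied to $O(L^2/|\omega|^2)$ cells. ∎

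## 5. The case of the square grid

Let $u=u_{m\delta_{\mathbf n}}$, and put
$$A=\frac{g_2m}{\pi N^4},\qquad R=NA^{-1/4},\qquad H(x)=AN^2h(x/N).$$
We assume $\log N\le A\le2\log N$. By Lemma 2.3,
$$mG(x,\mathbf n)=H(x)+O(A)\qquad\text{on }Q_{N/2}.\tag{11}$$
By (2), $R$ is the distance at which $H-Ax_1x_2$ reaches the order of $|x|^2$. We follow the coefficient of $x_1x_2$ in $u$ from scale $N$ down to $R$ using Proposition 4.7. We then follow it from $R$ down to $1$ using Proposition 4.6.

### 5.1 The outer scales

**Lemma 5.1.** *On $Q_R$, we have $u=\big(A-\frac\rho{2\pi}\log A\big)x_1x_2+O(R^2)$.*

**Proof:** Let
$$T=\frac1\pi\operatorname{Im}\big(z^2\log(z/N)\big)+\frac{x_2^2}2,\qquad U=mG(\cdot,\mathbf n)+\rho T,\qquad\varphi=R^{1/2}(x_1x_2)^{3/4}.$$
The function $T$ vanishes on the axes, has continuous Laplacian $1$, and has third derivatives $O(1/|x|)$. Its lattice Laplacian is bounded independently of $N$.

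By (2), we can fix $r_0<1/4$ such that $|F'''(z)|\asymp|z|^3$ and $|F''''(z)|\le C|z|^2$ for $|z|\le2r_0$. Put $L=r_0N$. By (1), $|u-U|\le CN^2$ on $Q_{2L}$. Lemma 2.4 therefore gives a constant $K_0$ with $|u-U|\le K_0x_1x_2$ for $L/2\le|x|_\infty\le L$. We claim that, for a large constant $K$,
$$|u-U|\le K_0x_1x_2+K\varphi\qquad\text{on }Q_L.\tag{12}$$
The constants $c,C$ below do not depend on $K$.

Suppose that $\pm(u-U)-K_0x_1x_2-K\varphi$ has a positive maximum over $Q_L$ at $x_0$. Let $s$ and $d$ be the larger and smaller coordinates of $x_0$, so that $1\le d\le s<L/2$. Put $\varepsilon=R/s$ and
$$\eta=-K\operatorname{tr}D^2\varphi(x_0)=\tfrac3{16}K\varphi(x_0)(s^{-2}+d^{-2})\asymp K\varepsilon^{1/2}(s/d)^{5/4}.$$
The second derivative of $t^{3/4}$ is concave, so $-K\Delta\varphi(x_0)\ge\eta$. As $\Delta(u-U)$ is bounded, maximality forces $\eta\le C$. For large $K$, it follows that $\varepsilon$ is small and $d\ge s\varepsilon^{1/2}$.

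Consider the ball of radius $\ell=s\varepsilon^3$ about $x_0$. It lies well inside $Q_L$, since $\ell\le\varepsilon^{5/2}d$. Also $\varepsilon\ge A^{-1/4}$ and $\ell\ge NA^{-3/4}$. On this ball and its lattice boundary we have the following estimates.

- The fourth derivatives of $H$ are $O(s^2/R^4)$. So $H$ equals its cubic Taylor polynomial at $x_0$ up to $O(\varepsilon^2\ell^2)$.
- The leading part of that polynomial is $\operatorname{Re}(z^3/6\omega)$, with $|\omega|\asymp R^4/s^3=\varepsilon\ell$. In particular, $cN/A\le|\omega|\le\ell$.
- The third derivatives of $T$ and $K\varphi$ are $O((1+\eta)/d)=O(1/d)$. So these functions equal their quadratic Taylor polynomials up to $O(\varepsilon^2\ell^2)$.
- The error in (11) is $O(\varepsilon^2\ell^2)$.

Hence there is a cubic polynomial $P$, with this leading part and with $\Delta P=\rho$, such that
$$U\pm(K_0x_1x_2+K\varphi)=P\mp\tfrac\eta4|x-x_0|^2+O(\varepsilon^2\ell^2).$$
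Take $V$ from Proposition 4.7, so that $|V-P|\le C\varepsilon^2\ell^2$. By maximality at $x_0$, every $x$ on the boundary of the ball satisfies
$$\pm(u-V)(x)\le\pm(u-V)(x_0)-\tfrac\eta4\ell^2+C\varepsilon^2\ell^2.$$

Now apply Lemma 3.3 to the ball, with $r=|\omega|^{1/2}$. Its error term is $O(|\omega|^{-\delta/4}\ell^2)$, which is less than $\varepsilon^2\ell^2$ for large $N$. We conclude that $\eta\le C\varepsilon^2$. For large $K$, this contradicts $\eta\ge cK\varepsilon^{1/2}$. So (12) holds.

On $Q_R$ we have $\varphi\le R^2$, and $mG(x,\mathbf n)=Ax_1x_2+O(R^2)$ by (2) and (11). There also $T=\frac2\pi x_1x_2\log(R/N)+O(R^2)$. Since $\log(R/N)=-\frac14\log A$, the lemma follows. ∎

### 5.2 The inner scales

**Lemma 5.2.** *Let $t_0=A-\frac\rho{2\pi}\log A-\kappa\log R$. Then, on $Q_{R/8}\cap\Lambda$,*
$$u(x)=\big(t_0+\kappa\log|x|+O(1)\big)x_1x_2.$$

**Proof:** Let $V_t$ be as in Proposition 4.6, and let $L_0\in[R/4,R/2]$ be a power of two. Lemmas 5.1 and 2.4, with part (a) of that proposition, give $V_{t_0-C}\le u\le V_{t_0+C}$ on the boundary of the square $Q_{L_0}$.

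Suppose that $u\le V_t$ on the boundary of $Q_L$, where $L\le L_0$ is a power of two exceeding a fixed large constant. Lemma 3.3 with $r=\sqrt L$, and parts (b) and (c), give
$$u-V_t\le CL^{2-\delta/4}\qquad\text{on }Q_L.\tag{13}$$
By Lemma 2.4, $u-V_t\le CL^{-\delta/8}x_1x_2$ for $L/4\le|x|_\infty\le L/2$. By part (d), $u\le V_{t'}$ on this set, where $t'=t+CL^{-\delta/8}$. In particular, $u\le V_{t'}$ on the boundary of $Q_{L/2}$.

We iterate this step. The increments $CL^{-\delta/8}$ have a bounded sum over powers of two. So $u\le V_{t_0+C}$ on $Q_{R/8}$, outside a square of constant size. On that square, (13) gives $u\le V_{t_0+C}+Cx_1x_2$. The lower bound is proved in the same way, and part (a) completes the proof. ∎

### 5.3 Transience class of $\mathrm{GRID}_n$: the expansion

**Theorem 5.3.**
$$\mathrm{tcl}(\mathrm{GRID}_n)=\frac{256\pi^3}{\Gamma(1/4)^8}\,n^4\big(\kappa\log n-\gamma\log\log n\big)+O(n^4).$$
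*The same formula holds for the largest transient stack of particles placed on one corner.*

**Proof:** Let $A_*=\kappa\log N-\gamma\log\log N$. Since $1<\kappa<2$, any $A=A_*+O(1)$ lies in the range assumed in this section. We have $\log R=\log N-\frac14\log A$, so
$$t_0=A-\kappa\log N+\gamma\log A=A-A_*+O(1),$$
uniformly over that range. Let $C_2$ be a large constant.

If $m=\lfloor\pi N^4(A_*-C_2)/g_2\rfloor$, then Lemma 5.2 gives $u(1,1)<0$. So this stack is transient.

If $m=\lceil\pi N^4(A_*+C_2)/g_2\rceil$, then Lemma 5.2 gives $u\ge0$ on $Q_{R/8}$. On the rest of $Q_{N/2}$, (1), (3) and Lemma 2.3 give
$$u\ge(cA-CA^{1/2})\,x_1x_2\ge0.$$

Lemma 3.1 now yields $\mathrm{tcl}(\mathrm{GRID}_n)=\pi N^4A_*/g_2+O(N^4)$. Replacing $N$ by $n$ changes the main term by $O(n^3\log n)$. ∎

## 6. The case of higher dimensional grids

Let $\mathrm{GRID}_n^d$ be the sandpile on $\{1,\dots,n\}^d$ in which every edge leaving the cube leads to the sink. Definition 2, inequality (1) and Lemmas 2.1 and 2.2 carry over with the same proofs, with $3$ replaced by $2d-1$. Here $\mathbf n=(n,\dots,n)$, and $Q_L$ denotes a cube.

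**Theorem 6.1.** *For each $d\ge3$ there is $c_d\in(0,\infty)$ with $\mathrm{tcl}(\mathrm{GRID}_n^d)=(c_d+o(1))\,n^{3d-2}$.*

**Proof:** Write $\Pi(x)=x_1\cdots x_d$. We need three estimates.

First, the gambler's ruin bound $\sum_jp_t(i,j)\le\min(1,Ci/\sqrt t)$ gives
$$G\mathbf1(x)\le\epsilon(x)\Pi(x),\qquad\epsilon(x)=\int_0^\infty\prod_{i=1}^d\min\Big(\frac1{x_i},\frac C{\sqrt t}\Big)dt.$$
As $d\ge3$, the function $\epsilon$ is bounded and tends to zero as $|x|\to\infty$.

Second, let $\tau$ be a large constant and $\tau N^2\le t\le2\tau N^2$. The first term dominates the sine expansion of $p_t(i,n)$, so $p_t(i,n)\ge ci/N^3$ for $i\le N/2$. Hence $G(x,\mathbf n)\ge cN^{2-3d}\Pi(x)$ on $Q_{N/2}$.

Third, separating variables as in Lemma 2.3 gives, for each fixed $x$,
$$N^{3d-2}G(x,\mathbf n)\to\beta_d\Pi(x),\qquad\beta_d=\sum_{j\in\mathbb Z_{>0}^{d-1}}\frac{\pi|j|}{\sinh\pi|j|}\prod_{i=1}^{d-1}(-1)^{j_i+1}2\pi^2j_i^2.$$
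By the second estimate, $\beta_d>0$.

Put $A_n=\beta_dN^{2-3d}\,\mathrm{tcl}(\mathrm{GRID}_n^d)$ and $o=(1,\dots,1)$. Two adjacent empty sites form a forbidden set, so $u_{m\delta_{\mathbf n}}(o)\le mG(o,\mathbf n)-c$. Thus $A_n\ge c$.

Take a transient $\sigma$ of maximum weight. After a reflection, $u_\sigma(y)<0$ for some $y\in Q_{N/2}$. On $Q_{N/2}$ we have
$$u_\sigma\ge|\sigma|G(\cdot,\mathbf n)-(2d-1)\epsilon\Pi.\tag{14}$$
So $A_n\le C\epsilon(y)$. Therefore both $A_n$ and $|y|$ are bounded independently of $n$.

Suppose $\liminf A_n<B<B'<\limsup A_n$. Fix an integer $L$ beyond the bound on $|y|$, such that $(2d-1)\epsilon(x)<(B'-B)/2$ when $|x|_\infty=L$. Choose $n$ and $n'$ large, with $A_n>B'$ and $A_{n'}<B$.

On the grid of side $n'$, let $u'$ be the function $u_{m'\delta_{\mathbf n'}}$, where $m'=\mathrm{tcl}(\mathrm{GRID}_{n'}^d)+1$. Then $u'$ is a solution inside $Q_L$, and $0\le u'\le(B+o(1))\Pi$ on $Q_L$. By (14), $u_\sigma\ge u'$ on the boundary of $Q_L$. Definition 2 then gives $u_\sigma(y)\ge u'(y)\ge0$, a contradiction. So $A_n$ converges. ∎

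## 7. Future work and Open problems

We have not identified the $O(n^4)$ term in Theorem 5.3. The corner function is invariant only under scaling by powers of $\lambda$. We therefore expect this term, divided by $n^4$, to oscillate with the fractional part of $\kappa\log R$. A proof would seem to need a uniqueness theorem for solutions in the quadrant.

The absence of a $z^4$ term in (2) comes from the symmetry of the square. On other rectangles, we expect the two regimes to meet at distance $n(\log n)^{-1/2}$, so that $\gamma$ is replaced by $2\gamma$.

Finally, Theorem 6.1 gives no formula for $c_d$. That constant is determined at the lattice scale near a corner, and we do not know its value even for $d=3$.
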